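# The independent spanning tree conjecture is false for every k ≥ 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zehavi and Itai conjectured in 1989 that every k-connected graph has k independent spanning trees rooted at any prescribed vertex. The conjecture is known to hold for k ≤ 4. We disprove it for every k ≥ 6, starting with an explicit 6-connected graph on 192 vertices. We also show that it fails for every k ≥ 6 even if the root may be chosen freely. The proof is elementary and uses no computer search.

## 1. Introduction

All graphs are finite, simple and undirected. Spanning trees of a graph are *independent with root r* if, for every vertex v, their v–r paths are pairwise internally disjoint. The trees may share edges.

**Conjecture (Zehavi–Itai [15], following Itai–Rodeh [11]).** Every k-connected graph has k independent spanning trees with any prescribed root.

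Menger's theorem gives k internally disjoint paths from each vertex to the root. The conjecture says that these paths can be chosen consistently for all vertices at once.

### Previous results

- The conjecture holds for k = 2 (Itai and Rodeh [11]), for k = 3 (Cheriyan and Maheshwari [3]; Zehavi and Itai [15]), and for k = 4 (Curran, Lee and Yu [4]).
- It holds for planar graphs (Huck [8, 10]).
- Every k-connected graph on n vertices has Ω(k/log² n) independent spanning trees (Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [2]).
- It holds with high probability in G(n,p) for C log n/n ≤ p ≤ 0.99 (Draganić, Frankston, Krivelevich, Pokrovskiy and Yepremyan [5]). Asymptotic versions hold for random regular graphs [5, 6].
- Its analogue for directed graphs is false for k ≥ 3 (Huck [9]).

The conjecture itself was still listed as open for all k ≥ 5 in November 2026 [13].

### The new result

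**Theorem 1.** Let k ≥ 6.

(a) There is a k-connected graph on 180 + 2k vertices with a vertex r that is not the root of any k independent spanning trees.

(b) There is a k-connected graph on 360 + 2k vertices in which no vertex is the root of k independent spanning trees.

Some authors also require the k paths from each vertex to be distinct. We do not assume this, so the theorem holds under either convention.

The only value of k left undecided is k = 5. We do not settle that case, nor the edge-connectivity version of the conjecture (see [7]).

### The idea

Our argument has a parallel in the *never-worse relation* of Le Roux and Pérez [12]. A state of a Markov chain is never worse than another if it is at least as likely to reach the target for every choice of positive transition probabilities on the underlying graph. Using their drift partitions, they show that such a forced comparison amounts to a missing pair of disjoint paths. In their two-sink setting, s₂ is never worse than s₁ for reaching t₁ exactly when there are no disjoint s₁–t₁ and s₂–t₂ paths.

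A similar principle holds with the choice of trees in place of the choice of probabilities. Suppose two tree paths from the same vertex enter a subgraph and must leave through two specified exits. If one pairing of entrances with exits cannot be realised by disjoint paths, then the other pairing is forced, whatever the trees are. We arrange these forced comparisons in a ring, so that each determines the next, and close the ring with a twist that makes them inconsistent.

The missing pairs of paths come from the classical planar obstruction (see [14]). Using one twist to create a parity obstruction is familiar from the Cai–Fürer–Immerman construction [1].

The main difficulty is that in an undirected ring a path could avoid the contradiction by going round the other way. Lemmas 6 and 7 prevent this. The proofs below use only elementary planar topology and do not depend on the cited theorems.

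## 2. The construction

### 2.1 A plane graph on 15 vertices

The graph Γ has vertices m, g, h and a⁺, a⁻, b⁺, b⁻, c⁺, c⁻, d⁺, d⁻, e⁺, e⁻, f⁺, f⁻. The table gives its edges and a straight-line drawing. The rows for a⁻, …, f⁻ are obtained by reflecting in the horizontal axis, which exchanges the superscripts + and −.

| Vertex | Position | Neighbours, counterclockwise |
|---|---|---|
| m | (10, 0) | b⁺, c⁺, c⁻, b⁻ |
| a⁺ | (0, 4) | a⁻, h, e⁺, b⁺ |
| b⁺ | (5, 6) | a⁺, e⁺, d⁺, c⁺, m |
| c⁺ | (8, 1) | b⁺, d⁺, g, c⁻, m |
| d⁺ | (6, 2) | b⁺, e⁺, f⁺, g, c⁺ |
| e⁺ | (3, 3) | b⁺, a⁺, h, f⁺, d⁺ |
| f⁺ | (4, 1) | d⁺, e⁺, h, f⁻, g |
| g | (6, 0) | c⁺, d⁺, f⁺, f⁻, d⁻, c⁻ |
| h | (2, 0) | f⁺, e⁺, a⁺, a⁻, e⁻, f⁻ |

The drawing triangulates the convex pentagon with counterclockwise boundary

$$m,\ b^+,\ a^+,\ a^-,\ b^-. \tag{1}$$

Its 23 triangles are:

- mb⁺c⁺, b⁺c⁺d⁺, b⁺d⁺e⁺, a⁺b⁺e⁺, a⁺e⁺h, e⁺f⁺h, d⁺e⁺f⁺, d⁺f⁺g, c⁺d⁺g;
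- the nine reflections of these;
- mc⁺c⁻, c⁺c⁻g, gf⁺f⁻, f⁺f⁻h, ha⁺a⁻.

We call the five vertices in (1) *ports*. We use two standard consequences of the Jordan curve theorem.

**(P1)** If two pairs of ports alternate in the cyclic order (1), then a path in Γ joining the first pair meets every path in Γ joining the second pair.

**(P2)** Suppose five paths in Γ join a non-port vertex v to the five ports and pairwise meet only in v. Then their first edges occur around v in the same counterclockwise order as their ends occur in (1).

### 2.2 The graph H_k

Take twelve disjoint copies of Γ, called *blocks*, in the cyclic order

$$L_0,\ R_0,\ L_1,\ R_1,\ \dots,\ L_5,\ R_5 .$$

This direction is *forward*, and the opposite one is *backward*. The blocks L_i and R_i have *index* i. Arithmetic on indices in {0, …, 5} is modulo 6. We identify the signs ± with ±1, and put

$$\varepsilon_0=-1,\qquad \varepsilon_1=\dots=\varepsilon_5=+1 .$$

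For each i ∈ {0, …, 5}, add the following edges, called *links*.

- **Narrow join.** For each sign σ, join $a^\sigma$ in L_i to $a^{\varepsilon_i\sigma}$ in R_i.
- **Wide join.** Join each of b⁺, m, b⁻ in R_i to the vertex of the same name in L_{i+1}.

Every port is incident with exactly one link. Let U be the set of the 180 block vertices.

Next add a clique Z = {z₀, …, z_{k−1}} and the following edges.

- For 0 ≤ i ≤ 5, join z_i to every vertex of L_i and R_i **except the vertices named b⁺ and b⁻**.
- For 6 ≤ j ≤ k − 1, join z_j to every vertex of U.

Call the resulting graph H_k. It has 180 + k vertices.

### 2.3 The counterexamples

The graph G_k consists of H_k, a disjoint clique X = {x₀, …, x_{k−1}}, and the k edges z_jx_j.

The graph G′_k consists of H_k, a second copy of H_k in which the copy of z_j is called x_j, and the k edges z_jx_j. Here too we write X = {x₀, …, x_{k−1}}.

These graphs have 180 + 2k and 360 + 2k vertices, respectively.

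## 3. Connectivity

**Lemma 2.** For every v ∈ U, there are k paths in H_k from v to the k vertices of Z that pairwise meet only in v.

*Proof.* Let v lie in a block B of index i. The following table gives five paths in B from v to the ports, pairwise meeting only in v. The initial vertex v is omitted, and a dash denotes the one-vertex path. Reflection covers the remaining vertices.

| v | to m | to b⁺ | to a⁺ | to a⁻ | to b⁻ |
|---|---|---|---|---|---|
| m | – | b⁺ | c⁺d⁺e⁺a⁺ | c⁻d⁻e⁻a⁻ | b⁻ |
| a⁺ | e⁺d⁺c⁺m | b⁺ | – | a⁻ | h e⁻b⁻ |
| b⁺ | m | – | a⁺ | e⁺h a⁻ | c⁺c⁻b⁻ |
| c⁺ | m | b⁺ | d⁺e⁺a⁺ | g f⁻e⁻a⁻ | c⁻b⁻ |
| d⁺ | c⁺m | b⁺ | e⁺a⁺ | f⁺h a⁻ | g d⁻b⁻ |
| e⁺ | d⁺c⁺m | b⁺ | a⁺ | h a⁻ | f⁺f⁻d⁻b⁻ |
| f⁺ | g c⁺m | d⁺b⁺ | e⁺a⁺ | h a⁻ | f⁻d⁻b⁻ |
| g | c⁺m | d⁺b⁺ | f⁺e⁺a⁺ | f⁻e⁻a⁻ | d⁻b⁻ |
| h | f⁺g c⁺m | e⁺b⁺ | a⁺ | a⁻ | e⁻b⁻ |

For j ≥ 6, reach z_j by the edge vz_j. Reach z_i by the edge vz_i, unless $v=b^\sigma$. In that case use $b^\sigma d^\sigma z_i$; the five paths from $b^\sigma$ avoid $d^\sigma$. It remains to extend the five paths in the table to the other five vertices among z₀, …, z₅.

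Consider the edges a⁺b⁺ and a⁻b⁻ of the blocks, together with the links not incident with a vertex named m. Along any run of fewer than twelve consecutive blocks, these edges form two disjoint paths, which we call *rails*. Each rail contains one of a⁺, a⁻ from every block of the run. In a block of index j, that vertex is adjacent to z_j.

Suppose B = R_i. Extend the paths as follows.

- From m, take the link to m in L_{i+1}, then go to z_{i+1}.
- From b⁺, follow its rail forward to the a-vertex in L_{i+2}, then go to z_{i+2}.
- From b⁻, follow its rail forward to the a-vertex in L_{i+3}, then go to z_{i+3}.
- From a⁺, follow its rail backward to the a-vertex in R_{i−1}, then go to z_{i−1}.
- From a⁻, follow its rail backward to the a-vertex in R_{i−2}, then go to z_{i−2}.

The forward extensions are pairwise disjoint. Outside B they visit only the blocks L_{i+1}, R_{i+1}, L_{i+2}, R_{i+2}, L_{i+3}. The backward extensions are disjoint, and outside B they visit only L_i, R_{i−1}, L_{i−1}, R_{i−2}. These two lists share no block, so the paths are as required.

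For B = L_i, exchange L with R, forward with backward, and i + t with i − t. ∎

**Corollary 3.** The graphs G_k and G′_k are k-connected.

*Proof.* Delete a set S of at most k − 1 vertices. At least one of the k disjoint edges z_jx_j survives. Since Z and X are cliques, (Z ∪ X) ∖ S induces a connected graph. Every other surviving vertex lies in a block, and at least one of its k paths from Lemma 2 avoids S. Hence the remaining graph is connected. ∎

## 4. There are no k independent spanning trees

Let G be G_k or G′_k, and let r be any vertex outside the first copy of H_k. Throughout this section, suppose for a contradiction that G has k independent spanning trees with root r.

### 4.1 Each tree has a fixed exit

Fix v ∈ U. Each of its k tree paths to r first leaves H_k along an edge z_jx_j. Different paths use different values of j, because z_j is an internal vertex of the path. This defines a bijection between the trees and {0, …, k − 1}.

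This bijection does not depend on v. Indeed, the tree assigned to j has x_j as the parent of z_j. If x_j ≠ r, at most one tree has this property, by independence of the paths from z_j. There is at most one j with x_j = r, and it must receive the one remaining tree.

Write T_j for the tree assigned to j. The v–r path in T_j contains z_j. It contains no other vertex of Z, since those lie on the other paths from v. All neighbours of U outside U belong to Z, so z_j is the first vertex of this path outside U.

Let Q_j(v) be its initial segment from v to z_j, and call j its *colour*. For all v ∈ U we have:

**(Q1)** Q_j(v) is a v–z_j path, and all its vertices other than z_j lie in U.

**(Q2)** If j ≠ l, then Q_j(v) and Q_l(v) meet only in v.

**(Q3)** If w ∈ U lies on Q_j(v), then the part of Q_j(v) from w onward is Q_j(w).

We use nothing else about the trees.

### 4.2 Paths inside a block

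**Lemma 4.** Let B be a block of index i. There is a bijection col_B from its ports to {0, …, 5} ∖ {i} such that, for every v ∈ B:

1. for each port p, the path from v of colour col_B(p) first leaves B along the link at p;
2. the path Q_i(v) stays in B until its final edge to z_i.

*Proof.* The block B has exactly k neighbours outside it: the five other ends of its links, the vertex z_i, and the k − 6 vertices z_j with j ≥ 6. Each path Q_j(v) has a first vertex outside B. By (Q2) these k vertices are distinct, so each neighbour of B occurs exactly once.

By (Q1), the path that leaves directly to z_j must have colour j. This proves the second assertion. It also shows that the five colours in {0, …, 5} ∖ {i} leave through the five links, one through each.

Suppose Q_j(v) leaves along the link pp′, where p ∈ B. By (Q3), Q_j(p) begins with pp′. By (Q2) applied at p, only one colour has this property. So the colour assigned to p does not depend on v. ∎

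For v ∈ B and a port p of B, let P(v,p) be the initial segment, up to p, of the path from v of colour col_B(p). These five paths lie in B and pairwise meet only in v. In particular, P(v,p) contains no port other than p and possibly v.

**Lemma 5.** In every block and for each sign σ,

$$P(m,a^\sigma)=m\,c^\sigma d^\sigma e^\sigma a^\sigma .$$

Thus this path contains every neighbour of $b^\sigma$ in the block.

*Proof.* The paths P(m,a⁺) and P(m,a⁻) avoid b⁺ and b⁻, so their first edges are mc⁺ and mc⁻ in some order. Suppose P(m,a⁻) begins with mc⁺. Replacing its first vertex by b⁺ gives a b⁺–a⁻ path disjoint from P(m,a⁺). The pairs {b⁺,a⁻} and {m,a⁺} alternate in (1), contradicting (P1). Hence P(m,a⁺) begins with mc⁺.

Now let v ∈ {c⁺,d⁺,e⁺}. This vertex has degree five in Γ, so each of its edges in Γ begins one of the five paths P(v,p). The edge vb⁺ must begin P(v,b⁺). By (P2), the next edge counterclockwise begins P(v,a⁺). From the table in Section 2.1, these next edges are c⁺d⁺, d⁺e⁺ and e⁺a⁺, respectively.

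By (Q3), P(m,a⁺) = m c⁺d⁺e⁺a⁺. The other sign is symmetric. ∎

### 4.3 Paths around the ring

**A path Q_j(v), with 0 ≤ j ≤ 5, never returns to a block it has left.** If the block has index j, the path ends on leaving it. Otherwise, by (Q3) and Lemma 4, every visit to the block ends at its port of colour j. A second visit would repeat that port.

Links join only consecutive blocks. So if v lies in a block B of index different from j, then Q_j(v) travels round the ring in one direction until it first reaches a block of index j. The direction is determined by the port of B that has colour j. We say accordingly that B *sends j forward* or *sends j backward*.

- If B sends j forward, the last link of Q_j(v) leads from R_{j−1} to L_j.
- If B sends j backward, the last link of Q_j(v) leads from L_{j+1} to R_j.

**Lemma 6.** Let B and B′ be the two blocks of a wide join, in either order, and let B′ have index j. Then

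$$\operatorname{col}_B(m)=j,\qquad \operatorname{col}_B(b^\sigma)=\operatorname{col}_{B'}(a^\sigma)\quad(\sigma=\pm).$$

*Proof.* Fix v ∈ B. Three of its paths cross the wide join and enter B′ at b⁺, m and b⁻. From there on they are pairwise disjoint. None can leave B′ through one of these three ports, since it would return to B. By (Q3) and Lemma 4, their colours are therefore

$$j,\qquad \operatorname{col}_{B'}(a^+),\qquad \operatorname{col}_{B'}(a^-)$$

in some order. For the rest of the proof, vertex names refer to B′.

Suppose the path of colour j enters at b⁺. The other two paths then join {m,b⁻} to {a⁺,a⁻} inside B′. The pairs {m,a⁻} and {b⁻,a⁺} alternate in (1). By (P1), the path entering at m must therefore go to a⁺, so it follows P(m,a⁺). By Lemma 5 it contains every neighbour of b⁺ in B′.

The path of colour j stays in B′ until its final edge to z_j. Since b⁺ is not adjacent to z_j, its next vertex after b⁺ is a neighbour of b⁺ in B′. This contradicts disjointness. By symmetry, colour j cannot enter at b⁻ either, so it enters at m.

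The remaining two paths join {b⁺,b⁻} to {a⁺,a⁻}. The pairs {b⁺,a⁻} and {b⁻,a⁺} alternate, so (P1) forces $b^\sigma$ to be joined to $a^\sigma$. The links of a wide join preserve vertex names, and the lemma follows. ∎

In particular, the middle link between R_j and L_{j+1} carries colour j + 1 forward and colour j backward. This determines the direction of every path.

**Lemma 7.** The block R_i sends exactly the colours i + 1, i + 2, i + 3 forward.

*Proof.* Fix v ∈ R_i and j ∈ {i+1, i+2, i+3, i+4}. Suppose R_i sends j backward and j + 1 forward.

The path Q_j(v) crosses from L_{j+1} to R_j through the port of L_{j+1} of colour j. The path Q_{j+1}(v) crosses from R_j to L_{j+1} through the port of R_j of colour j + 1. By Lemma 6, both ports are named m. Hence both paths contain the vertex m of R_j. This vertex is not v, since j ≠ i, contradicting (Q2).

It follows that the colours sent forward form an initial segment of the list i + 1, …, i + 5. The block R_i has exactly three forward links, so by Lemma 4 this segment has length three. ∎

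### 4.4 The parity contradiction

By Lemmas 6 and 7, the port m of R_i has colour i + 1, and its ports b⁺, b⁻ have colours i + 2, i + 3 in some order. Define the sign s_i by

$$\operatorname{col}_{R_i}(b^{s_i})=i+2,\qquad \operatorname{col}_{R_i}(b^{-s_i})=i+3 .$$

**Lemma 8.** For every i, we have $s_{i+1}=-\varepsilon_{i+1}s_i$.

*Proof.* By Lemma 6, the ports $a^{s_i}$ and $a^{-s_i}$ of L_{i+1} have colours i + 2 and i + 3, respectively. Put $\sigma=\varepsilon_{i+1}s_i$, and fix v ∈ L_{i+1}. The paths Q_{i+2}(v) and Q_{i+3}(v) cross the narrow join and enter R_{i+1} at $a^\sigma$ and $a^{-\sigma}$, respectively.

In R_{i+1}, colour i + 2 leaves through m, and colour i + 3 leaves through $b^{s_{i+1}}$. So this block contains disjoint paths

$$\text{from } a^\sigma \text{ to } m \qquad\text{and}\qquad \text{from } a^{-\sigma}\text{ to } b^{s_{i+1}} .$$

For either value of σ, the pairs $\{a^\sigma,m\}$ and $\{a^{-\sigma},b^\sigma\}$ alternate in (1). By (P1), $s_{i+1}\ne\sigma$, so $s_{i+1}=-\sigma$. ∎

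Applying Lemma 8 six times gives

$$s_0=(-1)^6\,\varepsilon_0\varepsilon_1\cdots\varepsilon_5\,s_0=-s_0 ,$$

a contradiction. Hence G has no k independent spanning trees with root r.

**Proof of Theorem 1.** Both graphs are k-connected by Corollary 3. For (a), take G_k and r = x₀. For (b), take G′_k. Every vertex of G′_k lies outside one of its two copies of H_k, and the argument above applies with that copy as the first one. ∎
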